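# Serre's question for quasi-projective threefolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

By Cartan's Theorem B, a Stein manifold has no higher coherent cohomology. In 1953 Serre [Se] asked whether the sheaves of differential forms suffice for the converse.

*Question*: Let $Y$ be a complex manifold with $H^q(Y,\Omega^p)=0$ for all $p\ge 0$ and $q>0$. Is $Y$ Stein?

For domains spread over a Stein manifold the answer is yes [Lf]. Peternell [Pe] took up the question for surfaces and posed its algebraic counterpart, which Mohan Kumar [MK] settled in dimension two. His list contains surfaces with no non-constant regular function. This shows the main difficulty: even on an algebraic variety, the holomorphic functions must be built by transcendental means. For surfaces one usually turns to Ueda's theory; see [CFSTZ] for recent results. Zhang [Z1, Z2] studied threefolds under the algebraic hypothesis and asked for a criterion for them to be Stein.

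We answer Serre's question for quasi-projective threefolds. All cohomology below is analytic.

**Theorem 1.1.** *Let $Y$ be a smooth quasi-projective variety over $\mathbb C$ of dimension at most three. If $H^q(Y,\Omega^p)=0$ for all $p\ge0$ and $q>0$, then $Y$ is Stein.*

The proof uses the following criterion, which holds in every dimension and needs no assumption on the boundary.

**Theorem 1.2.** *Let $M$ be a projective manifold, $L$ a very ample line bundle on $M$, and $X\subset M$ any open set in the classical topology. Then $X$ is Stein if and only if*

*(a) $c_1(L)=0$ in $H^1(X,\Omega^1)$, and*

*(b) $H^q(X,L^k)=0$ for all $q>0$ and $k\ge 0$.*

**Corollary 1.3.** *Suppose that $X$ satisfies (a), that $H^q(X,\mathcal O)=0$ for $q>0$, and that $X\cap S$ is Stein for one smooth $S\in|L|$. Then $X$ is Stein. In particular, Serre's question has a positive answer for every open subset of a projective surface.*

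For a threefold, we examine the intersection form of the boundary on a hyperplane section. If it takes a positive value, the section is affine and the corollary applies. The degenerate case is ruled out by topology. The hard case is the negative definite one. There we extend sections from hyperplane sections to a neighbourhood of the boundary, and use them to produce infinitely many independent holomorphic 3-forms on it. This contradicts duality.

*Remark.* Theorem 1.1 does not classify the threefolds whose *algebraic* Hodge cohomology vanishes. The algebraic analogue of Theorem 1.2 is false: the ruled surface in the list of [MK] satisfies both conditions algebraically and is not affine.

*Sources of the method.* Lemma 2.1(1) is in the spirit of Gromov [Gr], and the sublevel set estimates are modelled on Kołodziej [Ko]. Positivity from Monge–Ampère equations goes back to Demailly and Păun [DP]. Lemma 2.3 combines Lamari's duality [La] with the Cauchy–Schwarz argument of Chiose [Ch] and Popovici [Po]. Lemma 3.4 adapts the gluing of Błocki and Kołodziej [BK]. Lemma 5.6 is a quantitative relative of Sibony's construction of closed currents on level sets [Sb]. Fornæss and Narasimhan [FN] combined Stein hypersurface sections with $H^1(\mathcal O)=0$ for domains in Stein spaces.

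## 2. Some preliminary lemmas

Both theorems are clear for curves. So let $M$ be connected of dimension $n\ge2$. Replacing $L$ by a power, we may assume that $M$ contains no line in the embedding given by $L$. Let $\omega$ be the Fubini–Study form and $dd^c=\frac i\pi\partial\bar\partial$. Condition (a) says that $\omega=\bar\partial\alpha$ on $X$ for a smooth $(1,0)$-form $\alpha$. By Stokes' theorem, $X$ then contains no compact curve.

We write psh for plurisubharmonic, and call $u$ *$a\omega$-psh* if $a\omega+dd^cu\ge0$. Thus $\log|s|$ is $k\omega$-psh when $s$ is a section of $L^k$. The letter $C$ denotes a constant that may change from line to line.

Standard facts on psh functions can be found in [D2]. We often use the Chern–Levine–Nirenberg (CLN) inequality: for uniformly bounded $\omega$-psh functions $w_i$, products of the currents $\omega+dd^cw_i$ have uniformly bounded mass on compact sets.

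**Lemma 2.1.** *Let $T$ be a smooth closed positive $(n-1,n-1)$-form on an open set $W\subset M$. For a real Lipschitz function $f$ with compact support in $W$, put $\mathcal E(f)=\int df\wedge d^cf\wedge T$.*

1. *If $\omega=\bar\partial\alpha$ near the support of $f$, then $\int f^2\omega\wedge T\le C\mathcal E(f)$. Here $C$ depends only on a bound for $|\alpha|$ on that support.*

2. *If $w$ is smooth and $a\omega$-psh, with $a\ge 0$ and $0\le w\le1$, then for an absolute constant $C$,*
$$\int f^2\,(dw\wedge d^cw+dd^cw+a\omega)\wedge T\le C\Big(\mathcal E(f)+a\int f^2\omega\wedge T\Big).$$

3. *Let $u$ be smooth on $\overline W$ and zero on $\partial W$, and let $\theta=\epsilon\omega+dd^cu\ge0$ with $\epsilon\ge0$. For $s,t>0$ put $f=\min(\max(-u-s,0),t)$. Then*
$$\mathcal E(f)\le t\int_{\{u<-s\}}\theta\wedge T .$$

**Proof**: Put $J=\int f^2\omega\wedge T$. In (1), Stokes' theorem and the Cauchy–Schwarz inequality give
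$$J=-2\int f\,\bar\partial f\wedge\alpha\wedge T\le C\sqrt{J\,\mathcal E(f)}.$$

In (2), put $I=\int f^2dw\wedge d^cw\wedge T$. Since $dd^cw^2\ge 2\,dw\wedge d^cw-2a\omega$, integration by parts gives $2I\le4\sqrt{I\mathcal E(f)}+2aJ$. Hence $I\le4\mathcal E(f)+2aJ$. Likewise $\int f^2dd^cw\wedge T\le2\sqrt{I\mathcal E(f)}$, and (2) follows.

In (3), we have $\mathcal E(f)=-\int df\wedge d^cu\wedge T=\int f\,dd^cu\wedge T\le\int f\,\theta\wedge T$. $\square$

Let $V\Subset V'$ be open sets with $\overline{V'}\ne M$. We say that $V'$ *encloses* $V$ if, for every $\lambda$, there is a smooth $\omega$-psh function $\phi$ near $\overline{V'}$ with $\phi\le1$ on $V$ and $\phi>\lambda$ on $\partial V'$. The point is that $V'$ does not depend on $\lambda$.

**Lemma 2.2.** *Suppose that $V'$ encloses $V$. There are constants $\epsilon_0\in(0,1]$ and $C$ with the following property. Let $0<\epsilon\le\epsilon_0$ and $0<\beta\le1$, and let $\mu$ be a smooth probability measure with compact support in $V$. Then there are an open set $W$ with $V\Subset W\Subset V'$ and a function $u\in C^\infty(\overline W)$ such that*
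$$u|_{\partial W}=0,\quad u\le1,\quad \theta:=\epsilon\omega+dd^cu>0,\quad \theta^n\ge e^{\beta u}\mu,\quad \int_W\theta^n\le C .$$

**Proof**: Choose $\phi$ as in the definition and a large regular value $\lambda<\min_{\partial V'}\phi$. Put $W=V'\cap\{\phi<\lambda\}$. Consider the Dirichlet problem
$$(\epsilon\omega+dd^cu)^n=e^{\beta u}\big(\mu+(\epsilon/2)^n\omega^n\big),\qquad u|_{\partial W}=0 .$$
The function $\underline u=\frac\epsilon2(\phi-\lambda)\le0$ satisfies $\epsilon\omega+dd^c\underline u\ge\frac\epsilon2\omega$. So it is a subsolution off $V$. It is also a subsolution on $V$ when $\lambda$ is large, because $\underline u\le\frac\epsilon2(1-\lambda)$ there.

By Guan and Li [GL, Theorem 1.1], such a problem, with smooth positive right side on a compact manifold with smooth boundary, has a smooth solution with $\theta>0$ as soon as it has a smooth subsolution with the same positivity and boundary values. This gives $u$.

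Since $\overline{V'}\ne M$, there is a smooth $h\ge0$ on $M$ with $(\omega+dd^ch)\wedge\omega^{n-1}=0$ on $V'$. The maximum principle gives $u\le\epsilon h$, so $u\le1$ for small $\epsilon_0$. The bound on the mass now follows from the equation. $\square$

We call any function $u$ obtained in this way, for any $\mu$ and $\beta$, an *$\epsilon$-solution*.

**Lemma 2.3.** *Let $\chi\ge0$ be smooth with compact support in $V$. Suppose that every $\epsilon$-solution satisfies*
$$\int_{\{u<-2\}}\chi\,\theta^{n-1}\wedge\omega\le A .$$
*Let $\mathcal F\subset L^1_{\rm loc}(V)$ be a compact convex set of $\epsilon\omega$-psh functions that contains all $\epsilon$-solutions. Then some $u\in\mathcal F$ satisfies $\epsilon\omega+dd^cu\ge\delta\chi\omega$, where $\delta>0$ depends only on $A$, $\chi$ and $V$.*

**Proof**: Applying CLN to $\max(u,-3)$, we get $\int\chi\,\theta^{n-1}\wedge\omega\le A'$ for all $\epsilon$-solutions, where $A'$ depends only on $A,\chi,V$. Put $\delta=1/(4nA')$ and suppose that the conclusion fails.

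By the Hahn–Banach theorem there is a smooth positive $(n-1,n-1)$-form $\Gamma$ with compact support in $V$ such that
$$\int(\epsilon\omega+dd^cu)\wedge\Gamma<\delta\int\chi\omega\wedge\Gamma\qquad(u\in\mathcal F).$$
The left side is non-negative, so we may scale $\Gamma$ to make $\mu=\chi\omega\wedge\Gamma$ a probability measure. As $\mathcal F$ is bounded in $L^1_{\rm loc}$, we can choose $\beta$ so small that $\int e^{\beta u/2}\mu\ge\frac12$ for all $u\in\mathcal F$.

Let $u$ be the $\epsilon$-solution for this $\mu$ and $\beta$. From $\omega\le(\operatorname{tr}_\theta\omega)\,\theta$ we get the pointwise inequality of densities
$$(\theta\wedge\Gamma)\,(\chi\,\theta^{n-1}\wedge\omega)\ \ge\ \tfrac1n\,\theta^n\,\mu\ \ge\ \tfrac1n\,e^{\beta u}\mu^2 .$$
The Cauchy–Schwarz inequality gives $A'\int\theta\wedge\Gamma\ge\frac1{4n}$, that is, $\int\theta\wedge\Gamma\ge\delta$. This is a contradiction. $\square$

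## 3. A criterion in all dimensions

Conditions (a) and (b) are necessary by Theorem B. In this section we assume them and prove that $X$ is Stein. Put $r=n-1$. By a *linear curve* we mean a transversal intersection of $r$ members of $|L|$. Such a curve is smooth and connected.

**Lemma 3.1.** *For each compact $K\subset X$ there is a compact $K'\subset X$ with the following property. Let $R$ be any linear curve, and let $g_m\in H^0(R\cap X,L^r)$ tend to zero uniformly on $R\cap K'$. Then the $g_m$ extend to sections $s_m\in H^0(X,L^r)$ that tend to zero uniformly on $K$.*

**Proof**: Fix a locally finite cover of $X$ by relatively compact Stein open sets $U_j$, and use Čech cochains for this cover, with coboundary $\check d$. Put $\mathcal K_i=\Lambda^i\mathbb C^r\otimes L^{r-i}$ for $0\le i\le r$. By (b), these sheaves have no higher cohomology on $X$.

By a seminorm on cochains we mean a maximum of finitely many sup norms over compact subsets of intersections of the $U_j$. Choose a seminorm $p_0$ on $0$-cochains that dominates the sup norm over $K$. By the open mapping theorem, we can choose $p_1,\dots,p_r$ in turn so that the following holds. Any sequence of $i$-cocycles of $\mathcal K_i$ that is null for $p_i$ is the coboundary of a sequence that is null for $p_{i-1}$.

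Let $J$ be the finite set of indices occurring in $p_0,\dots,p_r$, and let $K'$ be the closure of $\bigcup_{j\in J}U_j$. These choices do not involve $R$.

The equations of $R$ make $\mathcal K_\bullet$ into a Koszul resolution of $L^r|_R$, with differential $\iota$. We suppress the index $m$. Lift $g$ to a $0$-cochain $a_0$ of $\mathcal K_0$. Then choose $i$-cochains $a_i$ of $\mathcal K_i$ with $\iota a_i=\check da_{i-1}$. We have $\check da_r=0$.

Each component of $a_i$ is obtained by a lifting on a single Stein open set. So the open mapping theorem lets us arrange that the components with all indices in $J$ tend to zero locally uniformly. Thus $p_i(a_i)\to0$.

Put $b_{r+1}=0$. For $i=r,\dots,1$, the cochain $a_i-\iota b_{i+1}$ is a cocycle and is null for $p_i$. Write it as $\check db_i$ with $p_{i-1}(b_i)\to0$. Then $s=a_0-\iota b_1$ is the required section. $\square$

**Lemma 3.2.** *Every open set $V\Subset X$ is enclosed by some $V'\Subset X$.*

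**Proof**: By (a), $X\neq M$. Let $K'$ correspond to $K=\overline V$. We claim that every $z\in X$ close enough to $M\setminus X$ lies on a linear curve $R$, in a component of $R\setminus K'$ that contains a point $e\notin X$.

If not, there are counterexamples $z_j\to e\notin X$. We may assume that the lines joining $e$ to $z_j$ converge to a line $l$. The set $l\cap M$ is finite. At each of its points, the hyperplanes through $l$ have differentials that span a space of dimension at least $r$. So by Bertini's theorem some linear space $\Lambda\supset l$ of codimension $r$ is transversal to $M$.

Perturb $\Lambda$ to pass through $e$ and $z_j$. For large $j$ this gives a linear curve on which $e$ and $z_j$ lie in one small disc disjoint from $K'$. This proves the claim.

For such a point $z$, Runge's theorem on $R\setminus\{e\}$ gives a holomorphic function $h$ with $h(z)=1$ and $|h|<\frac12$ on $R\cap K'$. Apply Lemma 3.1 to $h^mg$, where $g\in H^0(M,L^r)$ and $g(z)\ne0$. We get sections of $L^r$ on $X$ for which $|s(z)|/\sup_V|s|$ is arbitrarily large.

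Choose $V'\Subset X$ containing $\overline V$ and so large that this applies to every $z\in\partial V'$. Given $\lambda$, compactness yields finitely many sections $s_j$ with $|s_j|\le1$ on $V$ and $\max_j|s_j|>e^{r\lambda}$ on $\partial V'$. For large $k$, the function
$$\phi=\frac1{2kr}\log\Big(1+\sum_j|s_j|^{2k}\Big)$$
has the required properties. $\square$

**Lemma 3.3.** *Near any compact subset of $X$ there is a psh function $u$ with $dd^cu\ge\delta'\omega$ for some $\delta'>0$, whose Lelong numbers vanish outside a countable set.*

**Proof**: Choose $V\Subset X$ and a cut-off function $\chi$ on $V$ that equals $1$ on a neighbourhood $V_0$ of the compact set. Let $V'\Subset X$ enclose $V$. Let $w$ range over the smooth $\omega$-psh functions on $V'$ with $0\le w\le1$, and put $\omega_w=\omega+dd^cw$.

The form $\alpha$ is bounded on $V'$. So for every $\epsilon$-solution $u$, the three parts of Lemma 2.1 give
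$$t\int_{\{u<-s-t\}}\omega_w\wedge T\le C\int_{\{u<-s\}}\theta\wedge T, \tag{1}$$
with $C$ independent of $\epsilon,u,w,T,s,t$. Taking $w=0$, $s=t=1$ and $T=\theta^{n-1}$, we see that the hypothesis of Lemma 2.3 holds with $A$ independent of $\epsilon$.

Next apply (1) with $s=jt$ and $T=\omega_w^{j-1}\wedge\theta^{n-j}$, for $j=1,\dots,n$. This yields
$$\int_{\{u<-(n+1)t\}}\omega_w^n\le Ct^{-n}.$$
Also $\int_V\omega_w^n\le C$ by CLN. Hence there is a constant $C_1$ such that
$$\int_V|u|^{\,n-1/2}\,\omega_w^n\le C_1\qquad\text{for all }w. \tag{2}$$

Let $\mathcal F$ be the set of all $\epsilon\omega$-psh functions $u\le1$ on $V$ that satisfy (2). It is convex, and it is compact by Fatou's lemma. Lemma 2.3 with $\epsilon\le\delta/2$ gives $u\in\mathcal F$ with $dd^cu\ge\frac\delta2\omega$ on $V_0$.

By Siu's theorem, the set where the Lelong number of $u$ is at least $c>0$ is analytic in $V_0$. It suffices to show that this set is discrete. If it is not, it contains the disc $z'=0$ in some coordinate ball $\{|z|\le1\}\subset V_0$, where $z=(z',z_n)$. The Schwarz lemma on the slices $z_n=\text{const}$ gives $u\le c\log|z'|+C$ for $|z|\le\frac12$.

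For large $t$ put
$$g_t=\frac1{2t}\log\big(|z'|^2+e^{-2t}\big),\qquad w=b\,\widetilde{\max}\big(g_t+3-6|z|^2,\ 0\big).$$
Here $\widetilde\max$ is a regularized maximum, equal to the maximum when the arguments differ by at least $1$. We have $|g_t|\le1$ on the ball, so $w$ extends by zero to $V'$.

For a small $b>0$ independent of $t$, this $w$ is allowed in (2), and $\omega_w\ge\frac12\omega+b\,dd^cg_t$ on $\{|z|\le\frac13\}$. By scaling in $z'$, the mass of $\omega_w^n$ on $\{|z'|\le e^{-t},\,|z_n|\le\frac14\}$ is at least $t^{1-n}/C$. On this set $|u|\ge ct-C$. So the left side of (2) grows at least like a multiple of $t^{1/2}$, which is impossible. $\square$

**Lemma 3.4.** *Near any compact subset of $X$ there is a continuous function $\psi$ with $dd^c\psi\ge2\omega$.*

**Proof**: Take $u$ from Lemma 3.3. Choose finitely many coordinate balls $B_i'\Subset B_i$, relatively compact in the domain of $u$, such that the $B_i'$ cover the compact set. Choose the radii so that all Lelong numbers of $u$ vanish on each $\partial B_i$.

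Let $u_{i,\eta}(z)$ be the maximum of $u$ on the ball of radius $\eta$ about $z$ in the $i$-th chart. This function is continuous near $\overline{B_i}$. It satisfies $dd^cu_{i,\eta}\ge\delta''\omega$, with $\delta''>0$ independent of small $\eta$.

It is also convex and increasing in $\log\eta$. So for a fixed small $\eta_0$, and for $k>1$ with $k\eta\le\eta_0$,
$$0\le u_{i,k\eta}-u_{i,\eta}\le\frac{u_{i,\eta_0}-u_{i,\eta}}{\log(\eta_0/\eta)}\,\log k .$$
As $\eta\to0$, the fraction decreases to the Lelong number. By Dini's theorem, the convergence is uniform on compact sets where that number is zero. Balls in two charts are comparable up to a fixed factor $k$. Hence $u_{i,\eta}-u_{j,\eta}\to0$ uniformly on $\partial B_i\cap\overline{B_j}$.

Choose smooth functions $\zeta_i$ equal to $0$ on $B_i'$ and to $-1$ near $\partial B_i$. Fix $\kappa>0$ with $\kappa\,dd^c\zeta_i\ge-\frac12\delta''\omega$, and consider
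$$\max\{u_{i,\eta}(z)+\kappa\zeta_i(z): z\in B_i\}$$
on $\bigcup B_j'$. For small $\eta$, the $i$-th term is not the largest near $\partial B_i$. So this function is continuous, and its $dd^c$ is at least $\frac12\delta''\omega$. A multiple of it is the required $\psi$. $\square$

**Proof of Theorem 1.2**: Let $V\Subset X$, let $V'\Subset X$ enclose $V$, and take $\psi$ near $\overline{V'}$ from Lemma 3.4. For $\phi$ as in the definition of enclosure, $\phi+\psi$ is continuous and strictly psh. If $\lambda$ is large, some sublevel set of $\phi+\psi$ in $V'$ contains $V$ and is relatively compact in $V'$. This sublevel set has a continuous strictly psh exhaustion, so it is Stein [Na].

Thus $X$ is an increasing union of Stein open sets. By the theorem of Markoe [Ma] and Silva [Sv], such a union is Stein if $H^1(X,\mathcal O)=0$. This is part of (b). $\square$

**Proof of Corollary 1.3**: The exact sequences $0\to L^{k-1}\to L^k\to L^k|_S\to0$ give (b) by induction on $k$. If $M$ is a surface, then $X\cap S$ is a curve with no compact component, by (a), and so it is Stein. $\square$

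## 4. Indefinite case

From now on $Y$ is a connected quasi-projective threefold satisfying the hypothesis of Theorem 1.1. Write $Y=M\setminus D$, where $M$ is smooth and projective and $D=\sum D_j$ has simple normal crossings. For a real ample class $H$, let $Q_H(F)=F^2\cdot H$, a quadratic form on the real divisors $F$ supported on $D$.

**Lemma 4.1.** *The divisor $D$ is non-empty and connected, and $H^2(M,\mathbb R)\to H^2(D,\mathbb R)$ is injective.*

**Proof**: By hypothesis, global holomorphic forms compute $H^*(Y,\mathbb C)$. So $H^i(Y,\mathbb C)=0$ for $i>3$. By Poincaré duality $H^i_c(Y,\mathbb C)=0$ for $i\le2$. Now use the long exact sequence of the pair $(M,D)$. $\square$

**Lemma 4.2.** *For some very ample $L$, the form $Q_L$ either takes a positive value or is negative definite.*

**Proof**: Suppose not. Then $Q_H$ is negative semi-definite for every real ample $H$, and it is degenerate for a very ample $H_0$. Let $P\ne0$ lie in the kernel of $Q_{H_0}$. The off-diagonal entries of $Q_{H_0}$ are non-negative. So we may replace the coefficients of $P$ by their absolute values, and assume that $P$ is effective.

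The linear function $H\mapsto P^2\cdot H$ is non-positive on the ample cone and vanishes at the interior point $H_0$. Hence it is zero, and in particular $P^2\cdot D_j=0$. Since also $P\cdot D_j\cdot H_0=0$, the Hodge index theorem shows that $P$ restricts to zero in $H^2(D_j,\mathbb R)$ for every $j$.

By [De, Proposition 8.2.7], the maps from $H^2(M,\mathbb R)$ to $H^2(D,\mathbb R)$ and to $\bigoplus_j H^2(D_j,\mathbb R)$ have the same kernel. By Lemma 4.1 the class of $P$ is zero. This is impossible for a non-zero effective divisor. $\square$

**Lemma 4.3.** *If $Q_L$ takes a positive value, then $Y$ is Stein.*

**Proof**: Let $S\in|L|$ be general. The curve $S\cap D$ is connected, and it supports a divisor of positive self-intersection. It meets every curve of $S$, because $Y$ contains no compact curve. A curve with these three properties is the support of an ample divisor (see the proof of [MK, Lemma 2.5]). So $S\cap Y$ is affine, and Corollary 1.3 applies. $\square$

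## 5. Definite case

To finish the proof of Theorem 1.1, we assume that $Q_L$ is negative definite and derive a contradiction. Throughout this section, a *neighbourhood* is an open neighbourhood of $D$ in $M$.

We use the following form of the $L^2$ existence theorem [D1, Théorème 5.1].

**(H)** *Let $G$ be a locally pseudoconvex open subset of a projective manifold, and let $\varphi$ be psh on $G$. Let $\xi$ be a smooth $\bar\partial$-closed $(0,1)$-form with values in the canonical bundle. Suppose that $\xi$ has compact support in an open set where $dd^c\varphi\ge\delta\omega$, and that $\int|\xi|^2e^{-2\varphi}<\infty$. Then $\xi=\bar\partial v$ with $\int|v|^2e^{-2\varphi}\le C\delta^{-1}\int|\xi|^2e^{-2\varphi}$.*

To obtain (H), one solves off a hyperplane section, where $G$ is Stein. The equation then extends across the section by the $L^2$ bound.

**Lemma 5.1.** *For $q=0,1$, restriction gives an isomorphism $H^q(M,K_M)\cong\varinjlim H^q(U,K_M)$, where $U$ runs over all neighbourhoods.*

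**Proof**: Since $H^q(Y,\mathcal O)=0$ for $q>0$, Serre duality applies and gives $H^i_c(Y,K_M)=0$ for $i\le2$. The lemma follows from the long exact sequence of cohomology with compact supports. $\square$

For smooth $S\in|L|$ we identify $(K_M\otimes L)|_S$ with $K_S$. In the next lemma it is essential that $U^\flat$ does not depend on $S$.

**Lemma 5.2.** *Every neighbourhood $U$ contains a connected neighbourhood $U^\flat$ such that the following holds for every smooth $S\in|L|$. Each bounded $g\in H^0(S\cap U,K_S)$ can be written on $S\cap U^\flat$ as*
$$g=s|_S+\gamma,\qquad s\in H^0(U^\flat,K_M\otimes L),\quad\gamma\in H^0(S,K_S),$$
*with $\sup|s|+\sup|\gamma|\le C_S\sup|g|$.*

*Moreover, suppose that $s$ is a section of $K_M\otimes L$ near $D$, that $\gamma\in H^0(S,K_S)$, and that $s|_S+\gamma=0$ near $S\cap D$. Then $s$ agrees near $D$ with a section on $M$.*

**Proof**: Let $U_j\subset U$ be a countable basis of neighbourhoods. Let $Z$ be the Fréchet space of smooth $\bar\partial$-closed $K_M$-valued $(0,1)$-forms on $U$. Let $Z_j$ be the Fréchet space of triples $(\xi,\xi',v)$, where $\xi\in Z$, $\xi'$ is such a form on $M$, and $\xi-\xi'=\bar\partial v$ on $U_j$.

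By Lemma 5.1, $Z$ is the union of the images of the $Z_j$. By the theorems of Baire and Banach, some $Z_j\to Z$ is onto. So the image of $H^1(U,K_M)$ in $H^1(U_j,K_M)$ comes from $H^1(M,K_M)$.

Now use the sequence $0\to K_M\to K_M\otimes L\to K_S\to0$. By Kodaira vanishing, the connecting map $H^0(S,K_S)\to H^1(M,K_M)$ is onto. Hence for every $g\in H^0(S\cap U,K_S)$ there is a $\gamma$ such that $g-\gamma$ lifts to a section $s$ on $U_j$. The open mapping theorem for $(g,s,\gamma)\mapsto g$ gives the estimate on any connected neighbourhood $U^\flat\Subset U_j$.

For the last assertion, the image of $\gamma$ in $H^1(M,K_M)$ vanishes near $D$. So it vanishes, by Lemma 5.1, and $\gamma$ lifts to a section $\tilde\gamma$ on $M$. Then $s+\tilde\gamma$ is the equation of $S$ times a section of $K_M$ near $D$. That section extends to $M$, again by Lemma 5.1. $\square$

**Lemma 5.3.** *There are finitely many continuous functions $\tau_i:M\to[-\infty,\infty)$, smooth on $Y$ and equal to $-\infty$ exactly on $D$, with the following property. Every point of $M$ lies on a smooth $S\in|L|$ such that, for some $i$ and some $\delta>0$, we have $dd^c(\tau_i|_S)\ge\delta\omega$ on $S\cap\{\tau_i<1\}$.*

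**Proof**: The form $Q_L$ is negative definite, with non-negative off-diagonal entries. So there is an effective divisor $F$ with support $D$ and $F\cdot D_j\cdot L<0$ for all $j$. Let $s_F$ be its canonical section.

Through a given point $z$ choose a smooth $S_0\in|L|$ meeting each $D_j$ in a smooth, hence irreducible, curve. Then $\mathcal O(-F)$ is ample on $S_0\cap D$. By [DP, Proposition 3.3], $\mathcal O(F)$ has a smooth metric whose curvature on $S_0$ is negative near $S_0\cap D$.

Put $\tau=\log|s_F|$. After rescaling the metric, the curvature is negative on $S\cap\{\tau\le1\}$ for all $S$ close to $S_0$. The Poincaré–Lelong formula gives the stated inequality. These surfaces $S$ cover an open set containing $z$, and $M$ is compact. $\square$

Put $U=\{\tau_i<-1\text{ for all }i\}$, and fix a neighbourhood $N\Subset U^\flat$.

**Lemma 5.4.** *For every neighbourhood $U'\Subset N$ there are a neighbourhood $U''\subset U'$ and a constant $c>0$ with the following property. For every $a>0$ there is a smooth $a\omega$-psh function $\rho_a$ on $N$ such that*
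$$0\le\rho_a\le1,\qquad \rho_a=0\ \text{ on }U'',\qquad \rho_a\ge c\ \text{ on }N\setminus U'.$$

**Proof**: Choose $b\ge1$ such that all $\tau_i\ge-b$ off $U'$. Put $U_0=\{\tau_i<-b-5\text{ for all }i\}$. We may take $U''=U_0^\flat$ to lie inside $U'$.

Fix $z\in\overline N\setminus U'$. Choose $S\ni z$ and $\tau=\tau_i$ by Lemma 5.3, and put $G=S\cap\{\tau<0\}$. For large $m$ there are $g_m\in H^0(G,K_S)$ with
$$|g_m(z)|=e^{m\tau(z)}\ge e^{-mb},\qquad\int_G|g_m|^2e^{-2m\tau}\le C .$$
Indeed, the Ohsawa–Takegoshi theorem gives such sections on a small coordinate ball about $z$. Cut them off, and correct them by (H) with the weight $m\tau$ plus a cut-off of $2\log|\cdot-z|$. Here and below the constants may depend on $z$ and $S$, but not on $m$.

The mean value inequality gives $|g_m|\le C$ on $S\cap U$, and $|g_m|\le Ce^{-m(b+4)}$ on $S\cap U_0$. Apply Lemma 5.2 to both $U$ and $U_0$. We obtain
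$$g_m=t_m|_S+\gamma_m\ \text{ on }S\cap U^\flat,\qquad g_m=t_m'|_S+\gamma_m'\ \text{ on }S\cap U''.$$
Here $t_m$ and $\gamma_m$ are bounded by $C$, while $t_m'$ and $\gamma_m'$ are bounded by $Ce^{-m(b+4)}$.

By the last part of Lemma 5.2, $t_m-t_m'$ extends from the connected set $U''$ to a section $e_m$ on $M$. The $e_m$ are bounded on $U''$ and lie in a finite dimensional space, so they are bounded on $M$. Moreover $e_m|_S=\gamma_m'-\gamma_m$ on all of $S$.

Put $s_m=t_m-e_m$. This section is bounded by $C$ on $U^\flat$. It equals $t_m'$ on $U''$, and it equals $g_m-\gamma_m'$ on $S\cap U^\flat$. So for large $m$, the function $v=\frac1m\log|s_m|$ is $a\omega$-psh on $U^\flat$ and satisfies
$$v\le1,\qquad v\le-b-3\ \text{ on }U'',\qquad v(z)>-b-1 .$$

By compactness, finitely many such functions $v_1,\dots,v_k$ satisfy $\max_j v_j>-b-1$ on $\overline N\setminus U'$. With a sufficiently fine regularized maximum, put
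$$\rho_a=\frac{\widetilde\max(v_1,\dots,v_k,-b-2)+b+2}{b+4},\qquad c=\frac1{b+4}.$$
This function has the required properties. $\square$

**Lemma 5.5.** *There are neighbourhoods $V\Subset V'\Subset N$ such that $V$ is connected and locally pseudoconvex, and $V'$ encloses $V$.*

**Proof**: Take small neighbourhoods $U'\Subset V'\Subset N$ and apply Lemma 5.4. Large multiples of $\rho_a$, with $a$ small, show that $V'$ encloses $U''$.

Apply the lemma again, to a neighbourhood $U_1'\Subset U''$, and let $c_1$ be the resulting constant. As $a\to0$, a subsequence of the new functions converges in $L^1_{\rm loc}(N)$ to a psh function $\rho$. It vanishes near $D$ and is at least $c_1$ off $\overline{U_1'}$. Let $V$ be the component of $\{\rho<c_1\}$ that contains $D$. $\square$

Fix these $V$ and $V'$. Apply Lemma 5.4 once more, to a neighbourhood $U'\Subset V$. From now on $U''$, $c$ and $\rho_a$ refer to this choice. Put
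$$\sigma_a=dd^c\rho_a^2+2a\omega\ \ge\ 2\,d\rho_a\wedge d^c\rho_a .$$
Recall that $\omega=\bar\partial\alpha$ on $Y$. The form $\alpha$ is bounded on the compact set $M\setminus U''$.

**Lemma 5.6.** *There is a constant $c_0>0$ such that $\int_{U'}\sigma_a^3\ge c_0$ for all $a$.*

**Proof**: Fix open intervals $I_1\Subset I_2\Subset I_3\Subset(0,c)$, and put $G_k=\{\rho_a\in I_k\}\subset U'\setminus U''$. Let $\kappa$ be a smooth function equal to $1$ on $I_k$ and supported in $I_{k+1}$. Lemma 2.1(1), applied to $f=\kappa(\rho_a)$, gives
$$\int_{G_k}\omega\wedge T\le C\int_{G_{k+1}}\sigma_a\wedge T .$$
Taking $T=\sigma_a\wedge\omega$ and then $T=\sigma_a^2$, we get
$$\int_{G_1}d\rho_a\wedge d^c\rho_a\wedge\omega^2\le C\int_{U'}\sigma_a^3 .$$

The left side is the Dirichlet integral of the truncation of $\rho_a$ to $\overline{I_1}$. This truncation extends by a constant to $M$. It takes two different fixed values on the fixed open sets $U''$ and $M\setminus\overline{U'}$. So the Poincaré inequality on $M$ bounds the left side from below, independently of $a$. $\square$

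Fix a smooth function $\chi\ge0$, not identically zero, with compact support in $V\setminus\overline{U'}$.

**Lemma 5.7.** *The $\epsilon$-solutions for the pair $V\subset V'$ are bounded in $L^1_{\rm loc}(V)$ and satisfy $\int_{\{u<-2\}}\chi\,\theta^2\wedge\omega\le A$. Both bounds are independent of $\epsilon$.*

**Proof**: Fix an $\epsilon$-solution $u$. Parts (2) and (3) of Lemma 2.1, with $w=\rho_a^2$, give
$$t\int_{\{u<-s-t\}}\sigma_a\wedge T\le C\int_{\{u<-s\}}\theta\wedge T+Cat\int_{\{u<-s\}}\omega\wedge T .$$
Take $s=jt$ and $T=\sigma_a^{j-1}\wedge\theta^{3-j}$ for $j=1,2,3$. Since $u$ is fixed and smooth, CLN shows that the last integral stays bounded as $a\to0$. Therefore
$$\limsup_{a\to0}\int_{\{u<-4t\}}\sigma_a^3\le Ct^{-3},$$
with $C$ independent of $u$ and $\epsilon$. By Lemma 5.6, $\sup_{U'}u\ge-C$. Now $u$ is $\omega$-psh, $u\le1$, and $V$ is connected. So the first bound follows from the usual compactness theorem for psh functions.

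For the second bound, take $f$ as in Lemma 2.1(3), with $s=t=1$ and $T=\theta^2$. Let $\kappa$ be smooth, equal to $0$ on $[0,c/2]$ and to $1$ on $[c,1]$. The function $f\kappa(\rho_a)$ vanishes on $U''$. So parts (1) and (2) of Lemma 2.1 give
$$\int f^2\kappa(\rho_a)^2\,\omega\wedge T\le C\Big(\mathcal E(f)+\int f^2d\rho_a\wedge d^c\rho_a\wedge T\Big)\le C\Big(\mathcal E(f)+a\int f^2\omega\wedge T\Big).$$
On $\{u<-2\}\setminus U'$ we have $f\kappa(\rho_a)=1$. Also $\mathcal E(f)\le\int\theta^3\le C$. Letting $a\to0$ proves the bound. $\square$

**Proof of Theorem 1.1**: Surfaces are covered by Corollary 1.3. For threefolds, by Lemmas 4.2 and 4.3, it remains to contradict the assumption of this section.

By Lemma 5.7, the closed convex hull of the $\epsilon$-solutions is compact in $L^1_{\rm loc}(V)$, and Lemma 2.3 applies to it with $\delta$ independent of $\epsilon$. Let $\epsilon\to0$ and pass to a subsequence. We obtain a psh function $u$ on $V$ with $dd^cu\ge\delta\chi\omega$.

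Choose any number of distinct points $x_1,\dots,x_k$ at which $\chi>0$ and the Lelong number of $u$ is zero. Let $\eta_j$ be cut-off functions supported in small disjoint coordinate balls about the $x_j$, and equal to $1$ near $x_j$. For large $m$, the function
$$\varphi=mu+3\sum_j\eta_j\log|z-x_j|$$
is psh on $V$ and strictly psh near the $x_j$. By Skoda's theorem, $e^{-2mu}$ is integrable near each $x_j$.

Take a smooth section $g$ of $K_M$ that is supported very close to the $x_j$, is holomorphic near each of them, and has prescribed values there. Solve $\bar\partial v=\bar\partial g$ by (H). The singularities of $\varphi$ force $v(x_j)=0$. So $g-v\in H^0(V,K_M)$ has the prescribed values.

Since $k$ is arbitrary, $H^0(V,K_M)$ is infinite dimensional. But $V$ is connected, so Lemma 5.1 embeds this space in $H^0(M,K_M)$. This contradiction proves the theorem. $\square$

**Remark**: Dimension three enters because the hyperplane sections are surfaces, on which the intersection form decides whether the boundary is ample or contractible. By Theorem 1.2, the quasi-projective case in higher dimensions reduces to showing that Serre's hypothesis implies $H^q(Y,L^k)=0$ for $q,k>0$. I have not been able to decide this for fourfolds.
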